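\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\eps}{\varepsilon}

\title{The Prime Decomposition of a Random Polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe how the knot type of a long random polygon divides into prime
factors. The results hold for the symmetric measure of Cantarella, Deguchi and
Shonkwiler, and for equilateral and Gaussian polygons.

We prove that knotting is localized: once summands tied in arcs of at most $m$
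edges have been removed from a random $n$-gon, the remaining knot has expected
crossing number $O(nm^{-\delta})$. In particular there is no giant prime factor.
Each prime knot occurs at a deterministic rate, and genus, bridge number and
hyperbolic volume obey laws of large numbers.

Global knots are nevertheless polynomially complicated. The largest prime factor
has crossing number between $n^{1/2-o(1)}$ and $n^{1-\delta/2}$, and the crossing
number of a typical prime factor has finite mean and infinite variance. The upper
bounds come from cut planes of Brownian motion. The lower bounds come from a local
configuration which forces distant strands into the same prime factor.
\end{abstract}

\section{Introduction}

In 1994, Diao, Pippenger and Sumners~\cite{DPS} proved that a long Gaussian random
polygon is very likely to be knotted, and Diao~\cite{Diao} soon did the same for
equilateral polygons. Like the earlier lattice arguments~\cite{SW,Pip}, their
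proofs find a short arc tied in a trefoil which the rest of the polygon leaves
alone. Jungreis~\cite{Jun} and Diao, Nardo and Sun~\cite{DNS} used knotted solid
tori to show that knotting also occurs on large scales. Arguments of this kind give
lower bounds on knot complexity (see also~\cite{SSW}). They do not say how much of
the knot is made of small summands, or what is left when those are taken away.

The expected answer to the first question is \emph{knot localization}: a long ring
should be essentially a connected sum of small knots, produced at a constant rate
per edge. There is a good deal of numerical evidence for this~\cite{Kat,Mar}. The
most extensive is due to Cantarella, Deguchi, Schumacher, Shonkwiler and
Uehara~\cite{CDSSU}, who count the prime summands of very long self-avoiding
polygons. They point out that even the convergence of the number of trefoils per
edge is unsettled. For polygons without excluded volume, such as those of the
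symmetric measure~\cite{CDS}, localization is not obviously true. Distant parts of
such a polygon touch and hook each other on every scale, and a projection has order
$n\log n$ crossings~\cite{DDKMS}. These contacts could plausibly join a positive
fraction of the polygon into one prime factor.

We show that they do not. Let $N_K$ be the number of summands of prime type $K$ in
a random $n$-gon, and let $\cro$ denote minimal crossing number. Our main estimate,
Theorem~\ref{thm:local}, is that for some $\delta>0$
\[
 \E\sum_{\cro(K)\ge m}\cro(K)\,N_K\le C\,n\,m^{-\delta}\qquad(1\le m\le n).
\]
Thus with high probability every prime factor has crossing number below
$n^{1-\delta/2}$. We deduce that $N_K/n$ converges to a constant $\rho_K>0$
(Theorem~\ref{thm:rates}), and that every additive invariant bounded by a multiple
of crossing number satisfies a law of large numbers. In the other direction,
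Theorem~\ref{thm:large} finds a single prime factor of genus at least $c\sqrt n$
whose exterior has a hyperbolic piece of volume at least $c\sqrt n$. It also shows
that $\sum\cro(K)^2\rho_K$ diverges.

The main idea behind the upper bounds is to use convexity. Pemantle proved that
Brownian motion in space has \emph{cut planes}, which separate its past from its
future (see Bass and Burdzy~\cite{BB}, who show that planar Brownian motion has no
cut lines). A cut plane survives when a polygon is inscribed in the path, and two
cut planes give a convex decomposing sphere. A typical vertex lies inside such
spheres on many scales. For the lower bounds we shrink the knotted solid tori of
\cite{Jun,DNS} to bounded size and use them to fasten two distant strands together.

Our results concern polygons without excluded volume. We do not prove the Poisson
law or the knot entropy conjecture discussed in~\cite{CDSSU}, and we do not
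determine the exponent of the largest factor.

\section{Random Polygons as Conditioned Random Walks}

Knots are oriented, and $[P]$ is the knot type of a polygon $P$. We write $\|K\|$
for the sum of the crossing numbers of the prime factors of $K$. By a theorem of
Lackenby~\cite{Lac},
\begin{equation}\label{eq:lack}
 \cro(K)\le\|K\|\le152\,\cro(K).
\end{equation}
The letters $c$ and $C$ denote positive constants which may change from line to
line, $B(x,r)$ is an open ball, and $n$ is always large.

\begin{definition}
Let $(S_k)_{k\in\Z}$ be a random walk in $\R^3$ with $S_0=0$. Its independent steps
$X_k=S_k-S_{k-1}$ have one of three laws: standard Gaussian, uniform on the unit
sphere, or the image of a standard Gaussian quaternion under the Hopf map. The
\emph{random polygon} $P_n$ consists of $n$ steps conditioned on $S_n=0$.
\end{definition}

The first two laws give Gaussian and equilateral polygons. The third gives the
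symmetric measure of~\cite{CDS} up to a random scale factor, which does not affect
knot type~\cite{CGKS}. Indeed, $n$ Gaussian quaternions form a complex $n\times2$
matrix whose polar factor is uniform on the Stiefel manifold and independent of the
Gram matrix. The sum of the edges is, in suitable coordinates, the traceless part
of that Gram matrix.

Each step law is rotation invariant and has an exponential moment. For $k\ge4$ the
vector $S_k$ has a bounded continuous density $p_k$, and by the local limit theorem
$k^{3/2}p_k(\sqrt k\,x)$ converges uniformly to a Gaussian density. The edges of
$P_n$ are exchangeable. With respect to independent steps, any $k\le3n/4$ of them
have density
\begin{equation}\label{eq:density}
 \frac{p_{n-k}(-X_1-\dots-X_k)}{p_n(0)}\le C.
\end{equation}
In particular, almost surely no four vertices are coplanar. For the walk we have
\begin{equation}\label{eq:ball}
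 \P(|S_k-x|\le R)\le CR^3k^{-3/2}\qquad(R\ge1,\ k\ge1).
\end{equation}

\begin{lemma}\label{lem:far}
Let $v$ be a given vertex of $P_n$ and let $R,w\ge1$. The probability that some
edge at least $w$ steps from $v$ meets $B(v,R)$ is at most $CR^3w^{-1/2}$.
\end{lemma}

\begin{proof}
Take $v=S_0$. If $[S_k,S_{k+1}]$ meets the ball then $|S_k|\le R+|X_{k+1}|$. For
$k\le n/2$ this has probability at most $CR^3k^{-3/2}$, by~\eqref{eq:density}
and~\eqref{eq:ball}. Sum over $k\ge w$ in both directions.
\end{proof}

A path or polygon is \emph{inscribed} in $P_n$ if its vertices are vertices of
$P_n$, taken in order. Each of its edges \emph{spans} an arc of $P_n$. A \emph{run}
is a set of consecutive vertices. The next lemma converts a count of vertices into
a count of crossings.

\begin{lemma}\label{lem:cross}
Let $A$ be a given arc of $m\ge2$ edges of $P_n$, or all of $P_n$ if $m=n$. Outside
an event of probability $Cm^{-10}$, every path or polygon with $s$ edges inscribed
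in $A$ has at most $Cs\log^{10}m$ crossings in vertical projection.
\end{lemma}

\begin{proof}
Put $\ell=\log^3m$. We claim that, outside an event of the stated probability,
vertices of $A$ which are $k$ steps apart are within distance $C\ell\sqrt k$, and
each vertical cylinder of radius $1$ contains at most $C\ell$ vertices of $A$.
Cutting $A$ in two and using~\eqref{eq:density}, we may assume that the steps are
independent. The first assertion then follows from Bernstein's inequality. For the
second, the projected walk lies in a given disk of radius $2$ at time $k$ with
probability at most $C/k$. Its expected number of visits is therefore at most
$C\log m$, from any starting point. By the Markov property it makes more than
$\ell$ visits with probability at most $Ce^{-c\ell/\log m}$. A union bound over the
first vertex in the cylinder proves the claim.

Charge each crossing to the edge of smaller span. Fix an edge $e$, and consider the
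edges which cross $e$ and have span in $[2^i,2^{i+1})$ at least that of $e$. The
arcs they span have disjoint interiors and lie in one vertical cylinder of radius
$C\ell2^{i/2}$. This cylinder contains at most $C\ell^32^i$ vertices, so there are
at most $C\ell^3$ such edges. Now sum over $i$ and $e$.
\end{proof}

\section{Convex Enclosures of Brownian Paths and Polygons}

We start from the following form of Pemantle's theorem. Let $W$ be Brownian motion
in $\R^3$, and let $\Gamma$ be the closed cap of unit vectors within angle $\pi/4$
of $e_1$.

\begin{proposition}[Pemantle; see~\cite{BB}]\label{prop:cut}
With positive probability there are $t\in[1,2]$ and $u\in\Gamma$ such that
$f(s)=\langle W_s-W_t,u\rangle$ satisfies
\[
 f\le0\text{ on }[0,t],\qquad f\ge0\text{ on }[t,3],\qquad f(0)\le-1,\qquad f(3)\ge1.
\]
\end{proposition}

Since everything below depends on this fact, we give a proof in
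Appendix~\ref{app}. Now let $W^+$ and $W^-$ be independent Brownian motions from
the origin.

\begin{definition}
Given $L$, let $\mathcal E(r)$ be the event that there are an open convex set $U$
with $B(0,5r)\subset U\subset B(0,Lr)$ and times $t^\pm$ such that, for each sign,
\begin{itemize}
\item $W^\pm[0,t^\pm]\subset\overline U$, and
\item if $I\subset[t^\pm,\infty)$ is a compact interval and $W^\pm(I)$ has diameter
at most $6r$, then the convex hull of $W^\pm(I)$ misses $U$.
\end{itemize}
\end{definition}

Events of this kind are projections of Borel sets, so they are measurable after
completion.

\begin{lemma}\label{lem:one}
There are $L$ and $p>0$ such that, for every $r$, the event $\mathcal E(r)$ has
probability at least $p$ conditionally on both paths up to their exits from
$B(0,r)$.
\end{lemma}

\begin{proof}
Choose $D$ so that, with positive probability, the path in
Proposition~\ref{prop:cut} has a cut and has diameter at most $D$. Put $A=10D+10$.
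With positive probability $W^+$ does all of the following:
\begin{enumerate}
\item for $s\in[0,1]$, $W^+_s$ is within $1/10$ of $sAe_1$;
\item on $[1,4]$ it has diameter at most $D$ and has a cut as in the proposition,
at time $t^+$ and with normal $u$;
\item for $s\in[0,1]$, $W^+_{4+s}-W^+_4$ is within $1/10$ of $10sAe_1$;
\item from time $5$ on it avoids $B(0,4A)$.
\end{enumerate}
Let $H^+=\{x:\langle x-W^+_{t^+},u\rangle<0\}$. Then $W^+[0,t^+]$ lies in
$\overline{H^+}$ and $W^+[t^+,5]$ misses $H^+$. Since $A/\sqrt2>2(D+1)$, the
half-space $H^+$ contains every point within $D+1$ of the segment $[-Ae_1,0]$.

Require the same behavior of $-W^-$, define $H^-$ correspondingly, and put
$U=H^+\cap H^-\cap B(0,3A)$. Then $U$ contains $B(0,1)$, and $\overline U$ contains
both initial arcs. A later piece of $W^\pm$ of diameter at most $A$ either lies in
the convex complement of $H^\pm$ or has a point outside $B(0,4A)$. In both cases
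its hull misses $U$. So $\mathcal E(1/5)$ has positive probability when $L=15A$,
and by scaling this probability is the same for every $r$.

The event $\mathcal E(r)$ depends only on the paths after they leave $B(0,2r)$.
From a point of $\overline B(0,r)$, the exit distribution on that sphere is at
least $2/9$ times the uniform one. The conditional bound follows.
\end{proof}

Fix an odd integer $M\ge4(L+6)/p$ and put $r_j=M^{j-1}$. Let $\xi_1,\xi_2,\dots$ be
independent events of probability $M^{-3}$, independent of the paths.

\begin{lemma}\label{lem:many}
There is $\lambda\in(1,M)$ such that, for $a\le b$, the probability that none of
the events $\xi_j\cap\mathcal E(r_j)$ with $a\le j\le b$ occurs is at most
$\lambda^{a-b}$.
\end{lemma}

\begin{proof}
Let $\mathcal F_j$ be generated by the paths up to their exits from $B(0,r_j)$ and
by $\xi_1,\dots,\xi_{j-1}$. We define a stopping time $T_j$ at which level $j$ is
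seen to fail. Put $T_j=j+1$ unless $\xi_j$ occurs and the paths stopped on leaving
$B(0,r_{j+1})$ satisfy the definition of $\mathcal E(r_j)$. In the latter case, let
$T_j$ be the least $k$ such that one of the paths returns to
$\overline B(0,(L+6)r_j)$ between its exits from $B(0,r_{j+1})$ and $B(0,r_k)$. If
there is no such $k$, then $T_j=\infty$ and $\xi_j\cap\mathcal E(r_j)$ occurs.

A Brownian motion at distance $R$ hits a ball of radius $r$ with probability $r/R$.
Together with Lemma~\ref{lem:one}, this gives
\[
 \P(T_j=\infty\mid\mathcal F_j)\ge\tfrac12pM^{-3},\qquad
 \P(j+t<T_j<\infty\mid\mathcal F_j)\le2(L+6)M^{-t}\quad(t\ge1).
\]
Hence $\E(\lambda^{T_j-j};\,T_j<\infty\mid\mathcal F_j)\le1$ for $\lambda$ close
enough to $1$. Set $j_0=a$ and $j_{i+1}=T_{j_i}$. Then
$\lambda^{j_i}\mathbf 1\{j_i<\infty\}$ is a nonnegative supermartingale. If all the
events fail it exceeds $\lambda^b$ at some stage, so the maximal inequality
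completes the proof.
\end{proof}

We now return to polygons. Let $J$ be the largest integer with $M^{8J}\le n/4$, and
translate $P_n$ by an independent uniform vector in $[0,M^J)^3$. A \emph{cube of
level $j$} is a set $M^j(z+[0,1)^3)$ with $z\in\Z^3$. Its \emph{center} is its
middle subcube of level $j-1$. A vertex is \emph{central at level $j$} if it lies
in the center of its cube. For a given vertex and $1\le j\le J$, these events
depend on different base-$M$ digits of its position. They can therefore serve as
the $\xi_j$.

\begin{definition}\label{def:enc}
A vertex $v$ of a path or polygon is \emph{enclosed at level $j$} if there is an
open convex set $U$ with $B(v,5r_j)\subset U\subset B(v,Lr_j)$ such that
\begin{enumerate}
\item[(i)] the vertices in $U$ form a run of at most $M^{3j}$ vertices;
\item[(ii)] every edge which meets $U$ has length at most $2r_j$;
\item[(iii)] every run of vertices outside $U$ of diameter at most $2r_j$ has
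convex hull disjoint from $U$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:enc}
There is $\beta\in(1/M,1)$ with the following property. For $j\le J$, the
probability that there is no level $i\le j$ at which a given vertex of $P_n$ is
both central and enclosed is at most $C\beta^j$.
\end{proposition}

\begin{proof}
Consider first the vertex $S_0$ of the infinite walk. By rotation invariance we can
inscribe the walk in $W^\pm$: draw the length of the next step independently, and
run the Brownian motion until it has moved that far from the current vertex. Almost
surely each vertex is interior to the convex hull of every Brownian arc starting
from it.

Suppose that $\mathcal E(r_i)$ occurs. By the last remark, the vertices in $U$ are
exactly those visited strictly before the times $t^\pm$, so they form a run. The
Brownian arc through a run of diameter at most $2r_i$ has diameter at most $6r_i$,
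which gives (iii). By~\eqref{eq:ball}, condition (ii) fails with probability at
most
\[
 C\,\E\big((Lr_i+|X_1|)^3;\,|X_1|>2r_i\big)\le CM^{-i}.
\]
If the run in (i) is too long, then $S_k$ or $S_{-k}$ lies in $B(0,Lr_i)$ for
$k=\lfloor M^{3i}/2\rfloor$. This also has probability at most $CM^{-i}$. Applying
Lemma~\ref{lem:many} to the levels $j/2\le i\le j$ proves the estimate for the
walk, with $\beta=\lambda^{-1/2}$.

Put $w=M^{8j}$. A vertex enclosed in the walk is enclosed in the path
$S_{-w},\dots,S_w$. By~\eqref{eq:density}, the estimate holds for the corresponding
arc of $P_n$. Enclosure in that arc implies enclosure in $P_n$ unless some other
edge meets $B(S_0,M^j)$. By Lemma~\ref{lem:far} this has probability at most
$CM^{-j}$.
\end{proof}

\section{Removing Summands One Scale at a Time}

Enclosures around different vertices may overlap. We use the cubes to organize
their removal.

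\begin{definition}
A \emph{bead} of a polygon is a run $v_a,\dots,v_b$, with at least three vertices
in it and at least three outside it, whose convex hull meets only edges having an
endpoint in the run. To \emph{remove} the bead is to replace it by the single edge
$v_av_b$, which we call a \emph{shortcut}.
\end{definition}

\begin{lemma}\label{lem:bead}
Let $P$ be a polygon in general position, and let $P'$ be the result of removing a
bead with $s$ vertices. Then $[P]=[P']\mathbin\#K$, where $K$ depends only on the
bead and its two adjacent edges. If the bead has $\chi$ crossings in projection,
then $\cro(K)\le\chi+Cs$.
\end{lemma}

\begin{proof}
A small closed neighborhood $B$ of the hull is a convex ball which meets $P$ in one
arc. Let $K$ be the knot type of this arc in $B$. The arc $P'\cap B$ consists of
three segments with linearly independent directions. Some linear function is
strictly monotone along it, so it is unknotted in $B$. This gives the connected
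sum. To draw $K$, extend the ends of $P\cap B$ along rays from a generic interior
point of $B$, and join the rays far away. The rays and the two partial edges add at
most $Cs$ crossings.
\end{proof}

We define inscribed polygons $P_n=P^0,P^1,\dots,P^J$ as follows. Let $Q$ be a cube
of level $j$ whose center contains a vertex of $P^{j-1}$. A bead of $P^{j-1}$ is
\emph{admissible} for $Q$ if it lies in $Q$, spans at most $M^{3j}$ edges of $P_n$,
and has every vertex of $P^{j-1}$ in the center of $Q$ as an interior vertex. In
each cube which has an admissible bead, remove one, namely the first in the
lexicographic order of the positions of its endpoints. The result is $P^j$.

Each new edge stays in its own cube, so removals in different cubes do not
interfere. Writing $K_Q$ for the knot removed in $Q$, we have
\begin{equation}\label{eq:sum}
 [P^{j-1}]=[P^j]\mathbin\#\mathop{\#}_{Q\text{ of level }j}K_Q .
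\end{equation}
Since the cubes are nested, induction shows that the arc of $P_n$ spanned by any
shortcut of $P^j$ lies in a single cube of level $j$.

\begin{lemma}\label{lem:delete}
A vertex of $P_n$ which is central and enclosed at level $j$ is not a vertex of
$P^j$.
\end{lemma}

\begin{proof}
Call the vertex $v$, and suppose that it belongs to $P^{j-1}$. Let $Q$ be its cube,
$r=r_j$, and $U$ as in Definition~\ref{def:enc}. Our choice of $M$ gives
$U\subset Q$. The vertices of $P^{j-1}$ in $U$ form a run containing $v$.

An edge of $P^{j-1}$ with no endpoint in $U$ spans a run of $P_n$ outside $U$, for
otherwise it would skip $v$. If it is a shortcut, that run has diameter at most
$\sqrt3\,r$, and the edge misses $U$ by (iii). If it is an original edge, it misses
$U$ by (ii) and (iii).

A vertex of $P^{j-1}$ in the center of $Q$ is within $2r$ of $v$, and its two edges
have length at most $2r$. So both of its neighbors lie in $U$. The vertices in $U$
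therefore form an admissible bead. Whichever admissible bead is removed has $v$ as
an interior vertex.
\end{proof}

\section{Localization of Knots}

We can now estimate the complexity of what is left after $j$ rounds.

\begin{proposition}\label{prop:rest}
For $0\le j\le J$ we have $\E\|[P^j]\|\le Cn\beta^{j/2}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:enc} and Lemma~\ref{lem:delete}, a given vertex belongs to
$P^i$ with probability at most $C\beta^i$.

For each bead removed at level $i$, share $\cro(K_Q)$ equally among its vertices.
Only vertices of $P^{i-1}$ receive a share, and no share exceeds $CM^{3i}$. Apply
Lemma~\ref{lem:cross} to the $2M^{3i}$ edges around a given vertex. Together with
Lemma~\ref{lem:bead}, it bounds that vertex's share by $Ci^{10}$ outside an event
of probability $CM^{-30i}$. Hence
\[
 \E\sum_{Q\text{ of level }i}\cro(K_Q)\le Cn\big(i^{10}\beta^i+M^{-27i}\big)
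 \le Cn\beta^{i/2}.
\]
Lemma~\ref{lem:cross} applied to all of $P_n$ likewise gives
$\E\cro([P^J])\le Cn\beta^J\log^{10}n+Cn^{-8}\le Cn\beta^{J/2}$. Now sum over $i>j$
and use~\eqref{eq:sum} and~\eqref{eq:lack}.
\end{proof}

\begin{theorem}\label{thm:local}
There is $\delta\in(0,1)$ such that the following hold for $1\le m\le n$.
\begin{enumerate}
\item[(a)] By successively removing beads which span at most $m$ edges of $P_n$,
one can reach a polygon $P'$ with $\E\cro([P'])\le Cnm^{-\delta}$.
\item[(b)] $\displaystyle\E\sum_{\cro(K)\ge m}\cro(K)N_K\le Cnm^{-\delta}$, where
the sum is over prime knots.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), take $P'=P^j$ with $j\le J$ maximal subject to $M^{3j}\le m$. For (b),
note that a knot removed at level $i$ has $\|K_Q\|\le C_0M^{6i}$. Take $j\le J$
maximal subject to $C_0M^{6j}<m$, or $j=0$ if there is no such $j$. Every prime
factor of crossing number at least $m$ is then a factor of $[P^j]$. In both cases
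$M^j\ge cm^{1/8}$, so Proposition~\ref{prop:rest} gives the result.
\end{proof}

\begin{corollary}\label{cor:nogiant}
With probability tending to one, every prime factor of $P_n$ has crossing number
less than $n^{1-\delta/2}$.
\end{corollary}

\begin{proof}
By (b), a factor of crossing number at least $m$ is present with probability at
most $Cnm^{-1-\delta}$. Take $m=n^{1-\delta/2}$.
\end{proof}

Localization also shows that the knot type carries little information.

\begin{corollary}
There is a set of $\exp\big(Cn(\log n)^{-\delta/2}\big)$ knot types which contains
$[P_n]$ with probability tending to one. Consequently two independent random
$n$-gons have the same knot type with probability $e^{-o(n)}$.
\end{corollary}

\begin{proof}
For some $A$ there are at most $A^s$ knots of crossing number at most
$s$~\cite{Wel}. Put $s=\log n/(2\log A)$. At most $\sqrt n$ prime knots have
crossing number below $s$, and each has multiplicity at most $n^2$, giving
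$e^{O(\sqrt n\log n)}$ possibilities. By (b) and Markov's inequality, the sum of
the other factors has crossing number at most $n(\log n)^{-\delta/2}$ with
probability tending to one. The last assertion follows from the Cauchy--Schwarz
inequality.
\end{proof}

\section{Knotting Rates and Laws of Large Numbers}\label{sec:rates}

To produce particular knots we use the usual device of prescribing a few steps
\cite{DPS,Diao}. Given finitely many disjoint smooth arcs, dilate them and
approximate them by polygonal arcs with unit edges, all lying in a ball $B(0,R)$.
Continue each end outward by unit edges, so far that a walk started near it misses
$B(0,3R)$ with probability at least $1/2$. This is possible by dominated
convergence in the sum used for Lemma~\ref{lem:far}. We call the result a
\emph{template}. In each of our models a walk follows an arc of a template to any
given accuracy with positive probability.

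\begin{theorem}\label{thm:rates}
There are constants $\rho_K>0$, one for each prime knot, such that
\[
 \E\sum_K\cro(K)\left|\frac{N_K}{n}-\rho_K\right|\longrightarrow0
 \qquad\text{and}\qquad
 \sum_{\cro(K)\ge s}\cro(K)\rho_K\le Cs^{-\delta}.
\]
\end{theorem}

\begin{proof}
Fix $K$ and $j$. Let $f_i$ be the number of $K$-summands in the beads of level at
most $j$ which are removed and start at the vertex $S_i$. It is bounded in terms of
$j$, and Proposition~\ref{prop:rest} gives
$\E|N_K-\sum_if_i|\le Cn\beta^{j/2}$.

What happens inside a cube of level $j$ during the first $j$ rounds is determined
by the edges of $P_n$ which meet that cube. Let $f_i^w$ be the value computed from
the path $S_{i-w},\dots,S_{i+w}$ alone, or zero if an end of this path lies in the
cube of $S_i$. By Lemma~\ref{lem:far}, $\E|f_i-f_i^w|\le C_jw^{-1/2}$. The variable
$f_i^w$ is a fixed bounded function of $2w$ edges and of $S_i$ modulo $M^j\Z^3$.
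The latter is uniform and independent of all the edges. By~\eqref{eq:density},
$\E f_i^w$ converges as $n\to\infty$.

Suppose that $i$ and $i'$ are more than $2w+h$ steps apart. Consider the shorter
arc containing both windows, and mark the $4w$ edges of the windows and $h$ edges
between them. By the local limit theorem, omitting the marked edges from the sum
in~\eqref{eq:density} changes the density by $o(1)$ in $L^1$, uniformly in $i$ and
$i'$. So, up to $o(1)$ in total variation, the marked edges are independent steps
and are independent of the rest of the arc. For large $h$, a sum of $h$ steps is
nearly uniform modulo $M^j\Z^3$ in total variation. The covariance of $f_i^w$ and
$f_{i'}^w$ is therefore uniformly small when $h$ and then $n$ are large. It follows
that $n^{-1}\sum_if_i^w$ converges in $L^2$ to a constant. Letting $w$ and then $j$
tend to infinity shows that $N_K/n$ converges in $L^1$ to a constant $\rho_K$.
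Theorem~\ref{thm:local}(b) and Fatou's lemma now give both displayed statements.

For positivity, take a template with one arc which ties $K$ in a ball inside
$B(0,R)$. With probability $\kappa>0$, the infinite walk follows it near $S_0$ and
has no other edge meeting $B(0,3R)$. By~\eqref{eq:density} and
Lemma~\ref{lem:far}, the same event at a given vertex of $P_n$ has probability at
least $\kappa-o(1)-Cw^{-1/2}$ for every fixed $w$. The ball of radius $R$ around
one occurrence meets boundedly many others, since their centers must be among its
template vertices. Disjoint balls give distinct summands, so $\E N_K\ge cn$.
\end{proof}

Let $\operatorname{vol}(K)$ be the total volume of the hyperbolic pieces in the JSJ
decomposition of the exterior of $K$.

\begin{corollary}
Let $\phi$ be a real knot invariant which is additive under connected sum and
satisfies $|\phi|\le C\cro$. Then
\[
 \frac{\phi([P_n])}{n}\longrightarrow\sum_K\rho_K\,\phi(K)\qquad\text{in }L^1 .
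\]
In particular, the number of prime factors, the genus, the bridge number, the braid
index and the volume of $[P_n]$ are each asymptotic to a positive constant times
$n$.
\end{corollary}

\begin{proof}
We have $\phi([P_n])=\sum_K\phi(K)N_K$, so Theorem~\ref{thm:rates} applies. The
listed invariants are nonnegative, additive and $O(\cro)$, after subtracting $1$
from the bridge number and the braid index. Each is then positive on the
figure-eight knot.
\end{proof}

\section{Fastening Strands into One Prime Factor}

We turn to the factors which are not small. We need a way to certify that two
distant strands belong to the same prime factor, whatever the rest of the polygon
does.

\begin{definition}
A \emph{clip} on a knot $P\subset S^3$ is a pair $(E,D)$. Here $E$ is a copy of the
figure-eight knot exterior disjoint from $P$, and $D$ is a meridian disk of the
complementary solid torus which $P$ crosses exactly twice, in the same direction.
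The two crossing points are the \emph{feet} of the clip. Clips are \emph{disjoint}
if the sets $E\cup D$ are disjoint. Two disjoint clips \emph{interlace} if their
feet alternate along $P$.
\end{definition}

One may picture two strands passing together through a knotted hole in a cube. A
regular neighborhood of $E\cup D$ is a ball, so a clip can be made as small as we
like. Since $P$ has winding number two in the solid torus, $\partial E$ is
incompressible in $S^3\setminus P$, and every closed curve in $E$ has even linking
number with $P$.

\begin{proposition}\label{prop:clips}
Any family of disjoint clips on $P$ can be distributed among the prime factors of
$P$. Each factor has a representative carrying the clips assigned to it, with their
feet in the same cyclic order, and interlacing clips go to the same factor. A knot
carrying $k$ disjoint clips has genus at least $2k$.
\end{proposition}

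\begin{proof}
Suppose that $P$ is composite. Among spheres which meet $P$ twice and have a
knotted arc on each side, choose $\Sigma$ to minimize first the number of
intersection curves with the tori $\partial E_i$ and then the number with the disks
$D_i$. A simple closed curve in $\Sigma\setminus P$ either bounds a disk there or
has linking number $\pm1$ with $P$.

Curves of $\Sigma\cap\partial E_i$ have even linking number, so they bound disks in
$\Sigma\setminus P$. An innermost one could be removed by an isotopy, since
$\partial E_i$ is incompressible and $S^3\setminus P$ is irreducible. Thus $\Sigma$
misses every $E_i$.

Suppose that $\Sigma$ meets $D_i$, and let $D'\subset D_i$ be an innermost disk. It
cannot contain both feet, since $\partial D'$ would then have linking number
$\pm2$. If it contains neither, surgery along $D'$ gives the same decomposition
with fewer curves. If it contains one, it cuts the knotted arc on one side of
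$\Sigma$ into two summands, at least one of them knotted. The sphere around that
summand is knotted on both sides and has fewer curves. Both cases contradict
minimality.

So each clip lies on one side of $\Sigma$ and is a clip on the corresponding
summand. Clips on opposite sides do not interlace. Induction on the number of
factors proves the first statement.

Given $k$ disjoint clips, re-embed the solid torus complementary to $E_1$ as an
untwisted, unknotted one, and let $P'$ be the image of $P$. The other clips lie in
the ball obtained by cutting along $D_1$, so they are clips on $P'$. Schubert's
inequality for a satellite of winding number two~\cite{Sch} gives
$g(P)\ge2g(4_1)+g(P')=2+g(P')$. The genus bound follows by induction.
\end{proof}

\begin{proposition}\label{prop:hyp}
Suppose that a prime knot $K$ carries $k\ge2$ disjoint clips, no two of which
interlace. Then the JSJ piece $Y$ of its exterior adjacent to $K$ is hyperbolic and
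has volume greater than $k$.
\end{proposition}

\begin{proof}
Each $E_i$ is hyperbolic with essential boundary, so we may take it to be a JSJ
piece. Every boundary torus $T$ of $Y$, other than the peripheral one, bounds a
solid torus $V\supset K$ on one side and a nontrivial knot exterior on the other.
Each $E_i$ lies in one of these knot exteriors. We claim that no two lie in the
same one.

Suppose that $E_1$ and $E_2$ lie beyond $T$. Isotope $T$ in the complement of
$K\cup E_1\cup E_2$ to meet $D_1\cup D_2$ minimally. It meets each $D_i$, because
it separates $\partial D_i$ from the feet. By incompressibility and minimality, an
innermost disk $D_i'\subset D_i$ contains a foot. Its boundary then links $K$, so
it is a meridian disk of $V$. If it contained only one foot, $K$ would be
composite, since $V$ is knotted and $T$ is not peripheral. So $D_1'$ and $D_2'$
each contain both feet. These disks cut $V$ into two balls, and $K$ crosses each of
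them in one direction only. Hence $K$ crosses them alternately and the clips
interlace, a contradiction.

Thus $Y$ has at least $k+1\ge3$ boundary tori. The Seifert pieces of a knot
exterior are torus knot exteriors, cable spaces and composing spaces, and the piece
adjacent to the knot is a composing space only for composite knots~\cite{Bud}. So
$Y$ is hyperbolic. By Adams~\cite{Ada}, a hyperbolic $3$-manifold with $k+1$ cusps
has volume at least $(k+1)v_3$, where $v_3>1$ is the volume of the regular ideal
tetrahedron.
\end{proof}

\section{Large Prime Factors}

Fix a template, as in Section~\ref{sec:rates}, with two oriented arcs $\alpha$ and
$\alpha'$ and two disjoint clips in $B(0,R)$. The \emph{long clip} has one foot on
each arc. The \emph{short clip} has both feet on $\alpha$, one on each side of the
foot of the long clip. To construct it, place the two sets $E\cup D$ first. Their
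complement is connected, so the arcs can be routed through the disks as required.
We arrange that $\alpha$ has a marked vertex at $0$ and that $\alpha'$ has one in
$B(0,R/2)$.

Call a pair of times $(s,t)$ a \emph{copy} if the polygon near times $s$ and $t$
follows $S_s+\alpha$ and $S_s+\alpha'$, with $S_s$ and $S_t$ as the marked
vertices. The accuracy is fixed, and fine enough that both clips persist. A copy is
\emph{clean} if no other edge meets $B(S_s,3R)$. It is \emph{$w$-clean} if no other
edge within $w$ steps of $s$ or $t$ does so.

Consider a block of $m\le n/4$ consecutive edges, with $m$ divisible by $9$. Let
$I_1,\dots,I_4$ be its second, fourth, sixth and eighth ninths. Let $Z$ and $Z'$
count the $w$-clean copies in $I_1\times I_3$ and in $I_2\times I_4$.

\begin{lemma}\label{lem:copies}
There is $c_1>0$, independent of $w$, such that for independent steps and all
$m\ge m_0(w)$,
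\[
 \P\big(\min(Z,Z')\ge c_1\sqrt m\,\big)\ge c_1 .
\]
\end{lemma}

\begin{proof}
Run two independent two-sided walks from $0$ and from $x$. Let $\kappa$ be the
integral over $x$ of the probability that they form a clean copy. By the
construction of templates, $\kappa>0$.

Fix one time in each $I_k$, say $s<s'<t<t'$, and condition on the steps within $w$
of these times. Then
\[
 S_t-S_s=G_1+G_2+y,\qquad S_{t'}-S_{s'}=G_2+G_3+y',
\]
where $y$ and $y'$ are known and the $G_i$ are independent sums of between $m/10$
and $m$ steps. If $|y|,|y'|\le\sqrt m$, the local limit theorem bounds the joint
density of these two vectors below by $cm^{-3}$ on $B(0,R)^2$. For fixed $w$ that
condition fails with probability $o(1)$. So $(s,t)$ and $(s',t')$ are both
$w$-clean copies with probability at least $c\kappa^2m^{-3}$. Summing gives
$\E ZZ'\ge cm$, with $c$ independent of $w$.

Next split the block at a time between $I_1$ and $I_3$, obtaining two independent
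walks from a common origin. Let $\ell(x)$ and $\ell'(x)$ count their vertices in
$B(x,2R)$. Then $Z\le C\int\ell\ell'$. Put
$G(x)=\sum_{k=0}^m\P(|S_k-x|\le4R)$. Ordering the visits in time gives
\[
 \E\prod_{i=1}^4\ell(x_i)\le\sum_{\sigma}\prod_{i=1}^4G(x_{\sigma(i)}-x_{\sigma(i-1)}),
\]
where $\sigma$ runs over the permutations of four letters and $x_{\sigma(0)}=0$.
The same holds for $\ell'$, so $\E Z^4\le C(\int G^2)^4$. By~\eqref{eq:ball},
\[
 \int G^2\le C\sum_{k,l=0}^m\P(|S_{k+l}|\le8R)\le C\sqrt m .
\]
Thus $\E Z^4\le Cm^2$, and likewise for $Z'$. The Paley--Zygmund inequality gives
$\P(ZZ'\ge cm)\ge c$. For a large constant $A$, the event
$\max(Z,Z')>A\sqrt m$ has less than half this probability, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:spoil}
In $P_n$, the expected number of copies counted by $Z$ or $Z'$ which are not clean
is at most $C\sqrt{m/w}$.
\end{lemma}

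\begin{proof}
Such a copy has $|S_s-S_t|\le R$, and some edge $X$ at least $w$ steps from $s$ and
$t$ meets $B(S_s,3R)$. The two vertices and this edge cut the polygon into three
arcs, each with displacement at most $4R+|X|$. Discard the longest arc.
By~\eqref{eq:density} and~\eqref{eq:ball}, the probability is at most
$C(k_1k_2)^{-3/2}$, where $k_1$ and $k_2$ are the lengths of the other two. One of
these is at least $m/20$ and the other is at least $w$. Summing over the edge gives
$Cm^{-3/2}w^{-1/2}$, and there are fewer than $m^2$ pairs $(s,t)$.
\end{proof}

\begin{theorem}\label{thm:large}
\begin{enumerate}
\item[(a)] For every $\eps>0$ there is $c>0$ such that, for large $n$, with
probability at least $1-\eps$ some prime factor of $P_n$ has genus at least
$c\sqrt n$ and has a hyperbolic JSJ piece of volume at least $c\sqrt n$.
\item[(b)] For all $s\ge1$,
\[
 \frac cs\le\sum_{\cro(K)\ge s}\cro(K)\rho_K\le\frac C{s^{\delta}} .
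\]
In particular $\sum\cro(K)\rho_K<\infty$ and $\sum\cro(K)^2\rho_K=\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call a block \emph{successful} if each of $I_1\times I_3$ and $I_2\times I_4$
contains at least $c_1\sqrt m/2$ clean copies. If the balls $B(S_s,R)$ of two clean
copies meet, then both marked vertices of one are template vertices of the other.
So each ball meets boundedly many others, and meets none belonging to the other
kind of pair or to a disjoint block. A successful block therefore has
$k\ge c\sqrt m$ clean copies with disjoint balls, including copies of both kinds.

Every long clip from $I_1\times I_3$ interlaces every long clip from
$I_2\times I_4$, and each short clip interlaces its own long clip. By
Proposition~\ref{prop:clips}, all these clips go to one prime factor, whose genus
is at least $4k$. No two short clips interlace, because the arcs between their feet
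lie in disjoint balls. By Proposition~\ref{prop:hyp}, that factor has a hyperbolic
piece of volume greater than $k$.

For (a), take $q$ disjoint blocks of length $m=9\lfloor n/(36q)\rfloor$. By
Lemma~\ref{lem:copies} and~\eqref{eq:density}, the probability that all of them
have $\min(Z,Z')<c_1\sqrt m$ is at most $C(1-c_1)^q$. Choose $q$ to make this less
than $\eps/2$. By Lemma~\ref{lem:spoil}, the probability that some block has more
than $c_1\sqrt m/2$ copies which are $w$-clean but not clean is at most
$Cqw^{-1/2}$. Choose $w$ to make this less than $\eps/2$. Outside these two events
some block is successful.

For (b), the same two lemmas show that, for a suitable fixed $w$ and every large
$m$, a given block of length $m$ is successful with probability at least $c_1/2$
once $n$ is large. Apply Proposition~\ref{prop:clips} to the clips from all the
successful blocks among $\lfloor n/m\rfloor$ disjoint ones. A factor which receives
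the clips of $b$ blocks has genus, and hence crossing number, at least
$cb\sqrt m$. Therefore
\[
 \E\sum_{\cro(K)\ge c\sqrt m}\cro(K)N_K\ge\frac{c'n}{\sqrt m}.
\]
Divide by $n$ and use Theorem~\ref{thm:rates} to pass to the limit. This gives the
lower bound for large $s$, and hence for all $s$. The upper bound is part of
Theorem~\ref{thm:rates}. Summing the lower bound over $s$ shows that
$\sum\cro(K)^2\rho_K$ diverges.
\end{proof}

By Theorem~\ref{thm:rates}, a uniformly chosen prime factor of $P_n$ has limiting
law $\rho_K/\sum_{K'}\rho_{K'}$. Part (b) says that its crossing number has finite
mean and infinite variance.

\section{Future Directions}

Corollary~\ref{cor:nogiant} and Theorem~\ref{thm:large} place the crossing number
of the largest prime factor between $n^{1/2-o(1)}$ and $n^{1-\delta/2}$. We
conjecture that it is $n^{d+o(1)}$ for an exponent $d$ strictly between $1/2$ and
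$1$, the same in all three models. The natural candidate is the dimension of the
set of times on a Brownian loop which lie inside no small decomposing sphere. Our
value of $\delta$ is very small and says little about $d$. Combining the
linear-time sampler of~\cite{CDS} with the diagram simplification used
in~\cite{CDSSU} may make it possible to measure this exponent.

We have not studied the fluctuations of $N_K$. A small knot stops being a summand
when a distant strand threads it, and such contacts are correlated over long
distances. We therefore expect the variance of $N_K$ in these models to have order
$n\log n$, in contrast with the Poisson behavior observed for self-avoiding
polygons.

Finally, Propositions~\ref{prop:clips} and~\ref{prop:hyp} apply to any model of
random knots, but the upper bounds need a supply of convex enclosures. Finding that
supply for self-avoiding polygons, or for polygons conditioned on their knot type,
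remains open.

\appendix
\section{The Proof of Proposition~\ref{prop:cut}}\label{app}

The proof is a second moment calculation in which one averages over the direction
of the plane as well as the time. For $\eps\in(0,1/10)$, let $A(t,u)$ be the event
that $f(s)=\langle W_s-W_t,u\rangle$ satisfies $f\le\eps$ on $[0,t]$, $f\ge-\eps$
on $[t,3]$, $f(0)\le-1$ and $f(3)\ge1$. By the reflection principle,
$c\eps^2\le\P(A(t,u))\le C\eps^2$ for $t\in[1,2]$. So the variable
\[
 Y=\eps^{-2}\int_1^2\int_\Gamma\mathbf 1_{A(t,u)}\,du\,dt
\]
has $\E Y\ge c$. We show that $\E Y^2\le C$.

Let $t'=t+h$ with $h\ge\eps^2$, and let $u,v\in\Gamma$ make an angle
$\theta\in(0,\pi/2]$. Condition on the increments in $[t,t']$ and put
$a=\eps+|W_{t'}-W_t|$. On $A(t,u)\cap A(t',v)$, consider the backward path
$W_{t-s}-W_t$, projected to the plane of $u$ and $v$. It reaches distance $1$ from
the origin while staying in the half-plane $\langle x,u\rangle\le\eps$ and in the
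wedge
\[
 \{x:\langle x,u\rangle\le a,\ \langle x,v\rangle\le a\}.
\]
This wedge has opening $\pi-\theta$, and its apex is within $2a$ of the origin.

Suppose that $a\le1/10$. The path reaches distance $a$ inside the half-plane with
probability at most $C\eps/a$. It is then within $3a$ of the apex. Put
$\gamma=\pi/(\pi-\theta)\in[1+\theta/\pi,2]$. The map $z\mapsto z^\gamma$ opens the
wedge to a half-plane, so the path goes on to distance $1/2$ from the apex with
probability at most $Ca^\gamma$, uniformly in $\theta$. Thus the conditions on the
backward path have probability at most $C\eps a^{\theta/\pi}$. For $a>1/10$ this
bound follows from the half-plane alone. The same bound holds for the independent
path after time $t'$.

Inside $[t,t']$ we retain only the event $H$ that
$\langle W_s-W_t,u\rangle\ge-\eps$ on the first half and
$\langle W_s-W_{t'},v\rangle\le\eps$ on the second. The halves are independent, and
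the reflection principle gives $\P(H)\le C\eps^2/h$ and $\E(a\mid H)\le C\sqrt h$.
Since $2\theta/\pi\le1$, Jensen's inequality yields
\[
 \P\big(A(t,u)\cap A(t',v)\big)\le C\eps^2\,\E\big(a^{2\theta/\pi};H\big)
 \le C\eps^4h^{-1+\theta/\pi}.
\]
Pairs of times with $h<\eps^2$ contribute at most $C$ to $\E Y^2$. Hence
\[
 \E Y^2\le C+C\int_\Gamma\int_\Gamma\int_0^1h^{-1+\theta/\pi}\,dh\,du\,dv
 =C+C\int_\Gamma\int_\Gamma\frac\pi\theta\,du\,dv,
\]
which is finite because $\Gamma$ is two-dimensional.

It follows that $\P(Y>0)\ge c$, uniformly in $\eps$. The events
$\bigcup_{t,u}A(t,u)$ decrease as $\eps\downarrow0$, so their intersection has
positive probability. On that intersection, compactness of $[1,2]\times\Gamma$
gives the required $t$ and $u$. \qed

\end{document}
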